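\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Minimizing half-harmonic maps]
{The singular set of minimizing half-harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Expressing the normal component of the half-Laplacian through the distance of the
harmonic extension from the target, we determine the optimal bound for the dimension
of the singular set of minimizing half-harmonic maps into $S^k$ for every $k\ne5,6$:
the codimension is $\min\{k+1,6\}$. Previously codimension $3$ was known. We also show
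that $x/|x|$ is a minimizing half-harmonic map in every dimension. For each $0<s<1$ we
find the optimal codimension for minimizing $s$-harmonic maps into spheres and
hemispheres of large dimension.
\end{abstract}

\maketitle

\section{Background and results}

\subsection{Minimizing half-harmonic maps}
Let $0<s<1$, $n\ge2$, and let $D\subset\R^n$ be open and bounded. A map
$u\colon\R^n\to S^k\subset\R^{k+1}$ is a \emph{minimizing $s$-harmonic map} in $D$ if
\begin{equation*}
  \mathcal E_s(u,D)=\iint_{(\R^n\times\R^n)\setminus(D^c\times D^c)}
  \frac{|u(x)-u(x')|^2}{|x-x'|^{n+2s}}\,dx\,dx'
\end{equation*}
is finite and does not exceed the energy of any map into $S^k$ which agrees with $u$
outside a compact subset of $D$. For $s=1/2$ these are the minimizers among the
half-harmonic maps of Da Lio-Rivi\`ere \cite{DR}. By Millot-Sire \cite{MS}, their harmonic
extensions are minimizing harmonic maps with free boundary on $S^k$, as studied by
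Duzaar-Steffen \cite{DS} and Hardt-Lin \cite{HL}.

A minimizer is smooth away from a relatively closed set $\sing(u)\subset D$. We say that
$u$ has property $(R_d)$ if
\begin{equation*}
  \sing(u)\ \hbox{ is }\
  \begin{cases}
   \hbox{empty}&\hbox{for }n<d,\\
   \hbox{discrete in }D&\hbox{for }n=d,\\
   \hbox{of Hausdorff dimension at most }n-d&\hbox{for }n>d.
  \end{cases}
\end{equation*}
Property $(R_2)$ was shown by Millot-Sire \cite{MS} for $s=1/2$ and by
Millot-Pegon-Schikorra \cite{MPS} for all $s$. For $s=1/2$, Millot-Pegon \cite{MP} proved
$(R_3)$ whenever $k\ge2$. They also showed that $x/|x|\colon\R^2\to S^1$ is minimizing,
so that $(R_2)$ is optimal for the circle. Finer regularity estimates may be found in the
recent papers \cite{BC}, \cite{HXZ}, \cite{KNS}. To our knowledge the optimal value of $d$
has remained unknown for every $k\ge3$, as has the minimality of $x/|x|$ in dimensions
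$3$, $4$, and $5$.

\subsection{The local analogue}
For harmonic maps, Schoen-Uhlenbeck \cite{SU} discovered that the singular set of
minimizers into $S^k$ shrinks as $k$ grows, until it reaches codimension $7$. For maps into
a hemisphere they and Giaquinta-Sou\v cek \cite{GS} obtained codimension $7$ for all $k$,
which is sharp for large $k$ by J\"ager-Kaul \cite{JK}. The bounds for spheres were improved by
Lin-Wang \cite{LW}, among others, and optimal bounds were recently obtained by X. Li \cite{Li}.
Minimality of $x/|x|$ is due to Brezis-Coron-Lieb \cite{BCL} for $n=3$ and to Lin \cite{Lin}
for all $n\ge3$; see also Coron-Gulliver \cite{CG}.

\subsection{Results}
Our main result is the following.

\begin{theorem}\label{thm1.1}
Let $s=1/2$, and set
\begin{equation*}
  d=k+1\ \hbox{ if }k\le4,\qquad d=5\ \hbox{ if }k=5,6,\qquad d=6\ \hbox{ if }k\ge7.
\end{equation*}

i) Every minimizing half-harmonic map into $S^k$ has property $(R_d)$.

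ii) If $k\ne5,6$, for every $n\ge d$ there is a minimizing half-harmonic map
$\R^n\to S^k$ whose singular set is a linear subspace of dimension $n-d$.
\end{theorem}

For $k=5,6$ our result is not complete. There are singular minimizers in dimension $6$, so
the optimal codimension is $5$ or $6$, but we cannot decide whether a point singularity
can occur in dimension $5$.

For $k\le4$ the examples in part ii) come from our second result.

\begin{theorem}\label{thm1.2}
For every $n\ge2$ the map $u_*(x)=x/|x|\colon\R^n\to S^{n-1}$ is a minimizing half-harmonic
map in every bounded open set.
\end{theorem}

For general $s$ let $n_*(s)$ be the least integer $n\ge2$ such that
\begin{equation}\label{1.1}
  \frac{\Gamma(\frac{n+1}2)\,\Gamma(\frac12+s)}{\Gamma(\frac{n+1}2-s)\,\Gamma(\frac12)}
  \le\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.
\end{equation}
This number is finite, as the two sides grow like $n^s$ and $n^{2s}$. We have $n_*(1/2)=6$,
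while $n_*(s)=4$ for $s$ near $0$ and $n_*(s)=7$ for $s$ near $1$.

\begin{theorem}\label{thm1.3}
Let $0<s<1$, $d=n_*(s)$, and let $u$ be a minimizing $s$-harmonic map into $S^k$.

i) There is $k_0(s)$ such that $u$ has property $(R_d)$ if $k\ge k_0(s)$.

ii) If $u^{k+1}\ge0$ on $\R^n$, then $u$ has property $(R_d)$, for any $k$.

iii) Both statements are optimal: for $k\ge d-1$ and $n\ge d$ the map
$(x',x'')\mapsto(x'/|x'|,0)\in S^k$, where $x'\in\R^d$, $x''\in\R^{n-d}$, is minimizing.
\end{theorem}

\subsection{Key features of the proof and related work}
The arguments in \cite{SU} and \cite{LW} depend on Bochner's formula, for which we know no
adequate nonlocal substitute. Instead we use an observation from Struwe's work
\cite{Struwe} on the half-harmonic map heat flow on the circle. If $U$ is the harmonic
extension of $u$, the normal component of $(-\Delta)^{1/2}u$ is the normal derivative of the
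distance of $U$ from the target, and this distance solves a Dirichlet problem whose right
hand side is quadratic in $\nabla U$. For a sphere we may take
\begin{equation}\label{1.2}
  \rho=1-|U|^2,\qquad -\Delta\rho=2|\nabla U|^2,\qquad\rho=0\ \hbox{ on the boundary}.
\end{equation}
In \cite{Struwe} this shows that the normal component is an error term when the energy is
small. In our problem the energy is not small, and the normal component is the potential
in the second variation. Equation \eqref{1.2} allows us to eliminate this potential exactly.
What remains is the Dirichlet integral of $\rho$, with a favorable sign, and this gain
is decisive in dimensions $3$, $4$, and $5$.

We test the second variation with conformal vector fields of the target, as has been customary
since Leung \cite{Leung} and Schoen-Uhlenbeck \cite{SU}. We correct them by Killing fields
determined by the mean value of $u$. We claim no novelty for the local counterpart of this
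step; compare \cite{Li}. The proof of Theorem \ref{thm1.2} adapts the null Lagrangian of
Lin \cite{Lin} to the harmonic extension, and the proof of Theorem \ref{thm1.3}.iii) is the
standard argument via Hardy's inequality.

\subsection{Outline}
Section \ref{Cones} reduces the regularity statements to Liouville theorems for stable cones.
The identities which follow from \eqref{1.2} are derived in Section \ref{Normal}.
They give a first estimate, valid for all $s$, in Section \ref{First}, and a
refined estimate for $s=1/2$ in Section \ref{Refined}. The singular minimizers are treated
in Section \ref{Examples}. Some elementary integrals are evaluated in the Appendix.

\subsection{Notation}
Points in $\R^{n+1}_+$ are written $X=(x,y)$, $y>0$. The sphere $\Sigma=S^{n-1}$ carries the
invariant probability measure $\sigma$, with $L^2$-norm $\|\cdot\|$. We expand functions on
$\Sigma$ in spherical harmonics as $f=\sum_{\ell\ge0}f_\ell$, and $\bar f=f_0$ is the mean value.
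On the hemisphere
\begin{equation*}
  \Omega=\{(\xi\sin\theta,\cos\theta);\ \xi\in\Sigma,\ 0\le\theta<\pi/2\}
\end{equation*}
we use the measure $d\omega=c_s\cos^{1-2s}\theta\,\sin^{n-1}\theta\,d\theta\,d\sigma$, where
$c_s=2^{2s-1}\Gamma(s)/\Gamma(1-s)$. Integrals without further specification are taken over
$\Omega$ with respect to $\omega$. Let $H=H^1(\Omega,d\omega)\cap L^\infty$, for functions with
values in any Euclidean space. Capital letters denote elements of $H$, and the corresponding
lower case letters their traces on $\Sigma=\partial\Omega$. A function in $H$ is called
harmonic if it minimizes $\int|\nabla F|^2$ for its trace. Finally, we set
\begin{equation*}
  c=(n-2s)^2/4.
\end{equation*}

\section{Reduction to stable cones}\label{Cones}
Let $U$ be the bounded solution of $\dv(y^{1-2s}\nabla U)=0$ with trace $u$. Then
$(-\Delta)^su=-c_s\lim_{y\to0}y^{1-2s}\partial_yU$ by Caffarelli-Silvestre \cite{CS}.
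The map $u$ is minimizing in $D$ if and only if
\begin{equation}\label{2.1}
  \int_{\R^{n+1}_+}y^{1-2s}\big(|\nabla(U+\Phi)|^2-|\nabla U|^2\big)dX\ge0
\end{equation}
for all $\Phi$ of finite energy, with compact support in $\R^{n+1}_+\cup D$, whose trace
$\phi$ satisfies $|u+\phi|=1$; see \cite{MS}, \cite{MPS}. Indeed, the infimum of the left hand
side over all such extensions of a given $\phi$ is a fixed positive multiple of
$\mathcal E_s(u+\phi,D)-\mathcal E_s(u,D)$.

We use the following results from \cite{MPS}; for $s=1/2$ see also \cite{MS}, \cite{MP}.
For $s<1/2$ part iii) rests on the work of Millot-Sire-Yu \cite{MSY}.

\begin{theorem}\label{thm2.1}
Let $u$ be minimizing in $D$.

i) For $x_0\in D$ and $r_i\downarrow0$, a subsequence of the maps $u(x_0+r_i\,\cdot)$ converges
almost everywhere to a tangent map, which is $0$-homogeneous and minimizing in every ball.
It is non-constant if and only if $x_0\in\sing(u)$. Limits of singular points of the rescaled
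maps are singular points of the tangent map.

ii) The set of singular points where no tangent map is translation invariant along a
subspace of dimension $j+1$ has Hausdorff dimension at most $j$.

iii) A tangent map which depends on only one variable is constant.
\end{theorem}

\begin{definition}
A \emph{stable cone} of dimension $n\ge2$ in $S^k$ is a map $U\in H$ with values in $\R^{k+1}$
and with $|u|=1$, such that for all $\Phi\in H$ with $\phi\cdot u=0$ we have
\begin{gather}
  \int\nabla U\cdot\nabla\Phi=0,\label{2.2}\\
  \int\Big(|\nabla\Phi|^2+c|\Phi|^2-\nabla U\cdot\nabla(|\Phi|^2U)\Big)\ge0.\label{2.3}
\end{gather}
\end{definition}

\begin{proposition}\label{prop2.3}
Suppose that all stable cones in $S^k$ of dimension $2\le j<d$ are constant. Then every minimizer
into $S^k$ has property $(R_d)$. The same is true if both cones and minimizers are required to
satisfy $u^{k+1}\ge0$.
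\end{proposition}

\begin{proof}
Let $u$ be a tangent map, with extension $U$. For bounded $\Phi$ of finite energy and compact
support with $\phi\cdot u=0$, we compare $U$ in \eqref{2.1} with
\begin{equation*}
  \frac{U+t\Phi}{\sqrt{1+t^2|\Phi|^2}}=U+t\Phi-\frac{t^2}2|\Phi|^2U+O(t^3).
\end{equation*}
This gives the half-space versions of \eqref{2.2} and \eqref{2.3}, with weight $y^{1-2s}$ and
without the term $c|\Phi|^2$. If $u$ depends only on $j\ge2$ variables, these relations pass to
$\R^{j+1}_+$ upon multiplying a test function by slowly varying cut-off functions of the
remaining variables. Now choose $\Phi=\chi(|X|)\Psi(X/|X|)$ with
$\chi\in C_c^\infty(]0,\infty[)$. Since $U$ is $0$-homogeneous, and since
\begin{equation*}
  \inf_\chi\int_0^\infty\chi'^2r^{j+1-2s}dr\Big/\int_0^\infty\chi^2r^{j-1-2s}dr=(j-2s)^2/4,
\end{equation*}
we see that $U$ defines a stable cone of dimension $j$.

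Hence a non-constant tangent map depends on at least $d$ variables. For $n\ne d$ the claim
now follows from Theorem \ref{thm2.1}. If $n=d$ and if singular points $x_i\ne x_0$ converge to
$x_0\in D$, the radii $r_i=|x_i-x_0|$ produce a tangent map with a singular point on the unit
sphere. A tangent map at that point is non-constant and invariant along a line, which is
impossible. Finally, the condition $u^{k+1}\ge0$ is inherited by tangent maps.
\end{proof}

\section{The normal component}\label{Normal}

\subsection{Separation of variables}
For a spherical harmonic $Y$ of degree $\ell$ and $0\le\gamma<n-2s$ there is the classical formula
\begin{equation*}
  (-\Delta)^s\big(|x|^{-\gamma}Y(x/|x|)\big)
  =2^{2s}\frac{\Gamma(\frac{\ell+n-\gamma}2)\Gamma(\frac{\ell+\gamma+2s}2)}
  {\Gamma(\frac{\ell+n-\gamma-2s}2)\Gamma(\frac{\ell+\gamma}2)}\,|x|^{-\gamma-2s}Y(x/|x|).
\end{equation*}
The restriction to $\Omega$ of the extension of $|x|^{-\gamma}Y$ minimizes
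$\int(|\nabla F|^2+tF^2)$ for its trace, where $t=\gamma(n-2s-\gamma)$. With $\gamma=0$ and
$\gamma=(n-2s)/2$ we find that, among all $F$ with trace $f$,
\begin{equation}\label{3.1}
  \min\int|\nabla F|^2=\sum_\ell\mu_\ell\|f_\ell\|^2,\qquad
  \min\int\big(|\nabla F|^2+c|F|^2\big)=\sum_\ell h_\ell\|f_\ell\|^2,
\end{equation}
where
\begin{equation*}
  \mu_\ell=2^{2s}\frac{\Gamma(\frac{\ell+n}2)\Gamma(\frac{\ell+2s}2)}
  {\Gamma(\frac{\ell+n-2s}2)\Gamma(\frac\ell2)},\qquad
  h_\ell=2^{2s}\frac{\Gamma(\frac\ell2+\frac{n+2s}4)^2}{\Gamma(\frac\ell2+\frac{n-2s}4)^2},
\end{equation*}
and $\mu_0=0$. Condition \eqref{1.1} says that $\mu_1\le h_0$. By the maximum principle the
minimizers in \eqref{3.1} are bounded if $f$ is.

For $0\le t\le c$ the minimizing extension of $Y$ has the form $g_{\ell,t}(\theta)Y$. The
equation for $g_{\ell,t}$ contains the potential $t+\ell(\ell+n-2)/\sin^2\theta$, which increases
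with $\ell$. Hence $\mu_\ell$ and $h_\ell$ are increasing, and $0\le g_{\ell+1,t}\le g_{\ell,t}$
by comparison. The derivative in $t$ of the minimal value is $\int g_{\ell,t}^2$ when $\|Y\|=1$.
It follows that
\begin{equation}\label{3.2}
  m_\ell:=h_\ell-\mu_\ell\ \hbox{ is positive and non-increasing in }\ell,\qquad m_0=h_0.
\end{equation}
We write $g_\ell=g_{\ell,0}$.

\subsection{The distance function}
From now on let $U$ be a stable cone. By \eqref{2.2} it is harmonic, so $|U|\le1$. The function
$\rho=1-|U|^2\in H$ is non-negative and has zero trace. For scalar $\Psi\in H$ let
\begin{equation}\label{3.3}
  \Lambda(\psi)=\int\nabla U\cdot\nabla(\Psi U)
  =\int\Big(\Psi|\nabla U|^2-\frac12\nabla\Psi\cdot\nabla\rho\Big).
\end{equation}
Since $U$ is harmonic, this depends only on the trace $\psi$. It is the weak form of the normal
component $u\cdot(-\Delta)^su$.

\begin{lemma}\label{lemma3.1}
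i) For all $\Phi\in H$ we have $\int\nabla U\cdot\nabla\Phi=\Lambda(\phi\cdot u)$.

ii) If $\Psi$ is harmonic, then $\Lambda(\psi)=\int\Psi|\nabla U|^2$. Moreover,
\begin{equation}\label{3.4}
  \int\rho|\nabla U|^2=\frac12\int|\nabla\rho|^2.
\end{equation}

iii) For all $F\in H$ we have
\begin{equation}\label{3.5}
  \int|\nabla(F\otimes U)|^2-\Lambda(|f|^2)=\int(1-\rho)|\nabla F|^2.
\end{equation}
\end{lemma}

\begin{proof}
For i) apply \eqref{2.2} to $\Phi-(\Phi\cdot U)U$. If $\Psi$ is harmonic, then
$\int\nabla\Psi\cdot\nabla\rho=0$, as $\rho$ has zero trace. Taking $\Psi=\rho$ in \eqref{3.3}
gives \eqref{3.4}. Part iii) follows from the pointwise identity
\begin{equation*}
  |\nabla(F\otimes U)|^2=|U|^2|\nabla F|^2+\nabla U\cdot\nabla(|F|^2U).\qedhere
\end{equation*}
\end{proof}

For traces $\phi$ of functions in $H$, with values in any Euclidean space, define
\begin{equation*}
  Q_0(\phi)=\sum_\ell\mu_\ell\|\phi_\ell\|^2-\Lambda(|\phi|^2),\qquad
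  Q(\phi)=Q_0(\phi)+\sum_\ell m_\ell\|\phi_\ell\|^2.
\end{equation*}
Both forms act componentwise, and we use the same letters for the associated bilinear forms.
By \eqref{2.3} and \eqref{3.1},
\begin{equation}\label{3.6}
  Q(\phi)\ge0\quad\hbox{whenever }\phi\cdot u=0.
\end{equation}
By Lemma \ref{lemma3.1}.i), every component of $u$ lies in the kernel of $Q_0$.
By \eqref{3.2} we have
\begin{equation}\label{3.7}
  Q(\phi)\le Q_0(\phi)+m_1\|\phi\|^2+(h_0-m_1)|\bar\phi|^2.
\end{equation}

\section{A first estimate}\label{First}
Let $w=u-\bar u$ and $a_\ell=\|u_\ell\|^2$, and set
\begin{equation*}
  V=\|w\|^2=1-a_0,\qquad E=\int|\nabla U|^2=\sum_\ell\mu_\ell a_\ell\ge\mu_1V.
\end{equation*}
The cone is non-constant if and only if $V>0$. Note that $Q_0(1)=-\Lambda(1)=-E$.
For a unit vector $e\in\R^{k+1}$ let
\begin{equation*}
  V_e=\|e\cdot w\|^2,\qquad E_e=\int|\nabla(e\cdot U)|^2.
\end{equation*}
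Our test fields are
\begin{equation}\label{4.1}
  \phi_e=(w\cdot u)\,e-(e\cdot u)\,w,
\end{equation}
which clearly satisfy $\phi_e\cdot u=0$.

\begin{proposition}\label{prop4.1}
For every unit vector $e$ there holds
\begin{equation}\label{4.2}
  E\le3E_e+m_1(V-V_e)+(h_0-m_1)|\bar\phi_e|^2\le3E_e+h_0(V-V_e).
\end{equation}
In particular, if the cone is non-constant, then
\begin{equation}\label{4.3}
  (k-2)\mu_1\le kh_0.
\end{equation}
\end{proposition}

\begin{proof}
Let $f=e\cdot u$. The difference of $\phi_e$ and $e-fu$ is $f\bar u-(\bar u\cdot u)e$, which
lies in the kernel of $Q_0$. By Lemma \ref{lemma3.1}.i) we have $\Lambda(f^2)=E_e$, and by
\eqref{3.1} and \eqref{3.5} we have $Q_0(fu)\le E_e$. Hence
\begin{equation*}
  Q_0(\phi_e)=Q_0(1)+2\Lambda(f^2)+Q_0(fu)\le-E+3E_e.
\end{equation*}
Let $w'$ and $u'$ be the components of $w$ and $u$ orthogonal to $e$. Then
$\phi_e=(w'\cdot u')e-fw'$, so that
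\begin{equation*}
  |\phi_e|^2=(w'\cdot u')^2+f^2|w'|^2\le|w'|^2.
\end{equation*}
Thus $|\bar\phi_e|^2\le\|\phi_e\|^2\le V-V_e$, and \eqref{4.2} follows from \eqref{3.6} and
\eqref{3.7}. Summing over an orthonormal basis we obtain $(k-2)E\le kh_0V$. This gives
\eqref{4.3} for $k\ge2$, and for $k=1$ there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}.i), ii)]
In each dimension $2\le n<n_*(s)$ we have $\mu_1>h_0$. Choose $k_0(s)$ such that
$(k-2)\mu_1>kh_0$ in these finitely many dimensions for all $k\ge k_0(s)$. Then i) follows
from \eqref{4.3} and Proposition \ref{prop2.3}.

For ii) let $U$ be a non-constant stable cone with $e\cdot u\ge0$, where $e=e_{k+1}$.
By Lemma \ref{lemma3.1}.i) with $\Phi\equiv e$, and by Lemma \ref{lemma3.1}.ii),
\begin{equation*}
  0=\Lambda(e\cdot u)=\int(e\cdot U)|\nabla U|^2.
\end{equation*}
The strong maximum principle forces $e\cdot U\equiv0$. Now \eqref{4.2} gives
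$\mu_1V\le E\le h_0V$, and the dimension of the cone is at least $n_*(s)$.
\end{proof}

\section{A refined estimate}\label{Refined}
In this section $s=1/2$. The relevant constants are as follows.
\begin{equation*}
\begin{array}{c|ccccc}
 n&2&3&4&5&6\\ \hline
 \mu_1&1&4/\pi&3/2&16/(3\pi)&15/8\\
 h_0&0.2284\ldots&2/\pi&1.0942\ldots&\pi/2&2.0562\ldots\\
 m_1&&\pi/2-4/\pi&0.5562\ldots&8/(3\pi)&
\end{array}
\end{equation*}
In particular, $n_*(1/2)=6$. In dimension $5$ we also need $\mu_2=15\pi/16$.

The extension of $u_*=x/|x|$ is $U_*=g(\theta)x/|x|$, where $g=g_1$ solves
\begin{equation}\label{5.1}
  (\sin^{n-1}\theta\,g')'=(n-1)\sin^{n-3}\theta\,g,\qquad g(0)=0,\quad g(\pi/2)=1,\quad
  g'(\pi/2)=\mu_1.
\end{equation}
Define
\begin{equation*}
  I=\int g^2,\qquad J=\int\big(2g^2g'^2-cg^4\big).
\end{equation*}
In the proof of Proposition \ref{prop4.1} we discarded the term in \eqref{3.5} which involves
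$\rho$. We now keep it.

\begin{proposition}\label{prop5.1}
Let $n\le5$, $k\ge2$. For a non-constant stable cone there holds
\begin{equation}\label{5.2}
  (k-2)\frac EV\le\max\Big\{(k-1)h_0-J,\ (k-1)m_1+\frac{c(n+1)}{n+1-c}\,I\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta=w\cdot u=1-\bar u\cdot u$. Summing $Q(\phi_e)\ge0$ over an orthonormal basis,
from \eqref{4.1} we obtain
\begin{equation}\label{5.3}
  0\le(k+1)Q(\eta)-2Q(\eta,w\cdot u)+Q(w\otimes u)=(k-1)Q(\eta)+Q(w\otimes u).
\end{equation}
Since $\bar u\cdot u$ is in the kernel of $Q_0$, we have $Q_0(\eta)=-E$. Moreover,
$\eta=V-\bar u\cdot w$ and $\|\bar u\cdot w\|^2\le a_0V$. Hence
\begin{equation}\label{5.4}
  Q(\eta)\le-E+h_0V^2+m_1a_0V.
\end{equation}

Let $W=U-\bar u$. We use $W\otimes U$ as an extension of $w\otimes u$. By \eqref{3.1},
\eqref{3.5}, and \eqref{3.4},
\begin{equation}\label{5.5}
  Q(w\otimes u)\le E-\frac12\int|\nabla\rho|^2+c\int|U|^2|W|^2.
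\end{equation}
For fixed $\theta$ the mean value of $|W|^2$ over $\Sigma$ is
\begin{equation*}
  G(\theta)=\sum_{\ell\ge1}a_\ell g_\ell(\theta)^2\le Vg(\theta)^2,
\end{equation*}
with equality at $\theta=\pi/2$. Thus $\rho=V-G+\rho^\circ$, where $\rho^\circ$ has zero trace
and zero mean for each $\theta$. With $Z=\bar u\cdot W$, which also has zero mean, we have
$|U|^2=a_0+G-\rho^\circ$ and $|W|^2=G-\rho^\circ-2Z$. Therefore
\begin{equation*}
  \int|U|^2|W|^2=\int\big(a_0G+G^2+(\rho^\circ)^2+2\rho^\circ Z\big),\qquad
  \int|\nabla\rho|^2=\int\big(G'^2+|\nabla\rho^\circ|^2\big).
\end{equation*}

On functions with zero mean for each $\theta$, the lowest Dirichlet eigenvalue of the
hemisphere is $2(n+1)$, attained by $x_iy$. As $c<n+1$ for $n\le5$, and as
$\int Z^2\le a_0\int G\le a_0VI$, the terms in \eqref{5.5} which contain $\rho^\circ$ are
bounded by
\begin{equation*}
  \int\big(-(n+1-c)(\rho^\circ)^2+2c\rho^\circ Z\big)\le\frac{c^2}{n+1-c}\,a_0VI.
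\end{equation*}
Next, $g^2=|U_*|^2$ is subharmonic, and $G-Vg^2\le0$ has zero trace. So
$\int(g^2)'(G-Vg^2)'\ge0$, and
\begin{equation*}
  \frac12\int G'^2\ge\frac{V^2}2\int\big((g^2)'\big)^2=2V^2\int g^2g'^2.
\end{equation*}
Bounding the remaining terms by means of $0\le G\le Vg^2$, we arrive at
\begin{equation}\label{5.6}
  Q(w\otimes u)\le E-JV^2+\frac{c(n+1)}{n+1-c}\,a_0VI.
\end{equation}
Insert \eqref{5.4} and \eqref{5.6} in \eqref{5.3} and divide by $V$. Since $V+a_0=1$, the
claim follows.
\end{proof}

In the Appendix we verify the bounds
\begin{equation}\label{5.7}
\begin{array}{c|ccc}
 n&3&4&5\\ \hline
 I<&0.357&0.277&0.316\\
 J>&0.29&0.298&0.131
\end{array}
\end{equation}

\begin{proposition}\label{prop5.2}
A stable cone of dimension $n$ in $S^k$ is constant if $n\le3$ and $k\ge3$, if $n=4$ and
$k\ge4$, or if $n=5$ and $k\ge7$.
\end{proposition}

\begin{proof}
Suppose that $V>0$. For $n=2$, $k\ge3$ we have $(k-2)\mu_1>kh_0$, contradicting \eqref{4.3}.

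For $n=3,4$ we show that both entries on the right of \eqref{5.2} are less than $(k-2)\mu_1$.
Since $m_1\le h_0<\mu_1$, it suffices to consider $k=n$. For $n=k=3$ we have
\begin{equation*}
  2h_0-J<2h_0=\mu_1,\qquad 2m_1+\tfrac43I<1.08<\mu_1.
\end{equation*}
For $n=k=4$ we have
\begin{equation*}
  3h_0-J<2.985<2\mu_1,\qquad 3m_1+\tfrac{45}{11}I<2.81<2\mu_1.
\end{equation*}
As $E\ge\mu_1V$, this contradicts \eqref{5.2}.

Now let $n=5$, $k\ge7$. Here \eqref{5.2} only shows that $u$ is close to its first harmonics.
Set
\begin{equation*}
  E_+=E-\mu_1V=\sum_{\ell\ge2}(\mu_\ell-\mu_1)a_\ell,\qquad V_+=\sum_{\ell\ge2}a_\ell.
\end{equation*}
By \eqref{5.2} and \eqref{5.7},
\begin{equation*}
  \frac EV\le\max\Big\{h_0+\frac{h_0-0.131}5,\ m_1+\frac{m_1+12\cdot0.316}5\Big\}<1.8588.
\end{equation*}
Since $\mu_1>1.6976$ and $\mu_2-\mu_1>1.247$, it follows that
\begin{equation}\label{5.8}
  E_+\le0.162\,V,\qquad V_+\le0.13\,V.
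\end{equation}

The first harmonic part $u_1$ is a linear map from $\R^5$ to $\R^{k+1}$. As $k+1\ge8$, there are
three orthonormal vectors $e_1,e_2,e_3$ orthogonal to its range. For each such vector $e$ the
function $e\cdot w$ contains only harmonics of degree $\ell\ge2$. Therefore $V_e\le V_+$, and the
mean value of $(e\cdot w)w$ has length at most $(V_eV_+)^{1/2}$. By \eqref{4.1}, $\bar\phi_e$ is
the difference of $Ve$ and this mean value, so
\begin{equation*}
  |\bar\phi_e|^2\le V^2-2VV_e+V_eV_+\le V(V-1.87\,V_e)\le V-1.87\,V_e.
\end{equation*}
The first inequality in \eqref{4.2} now gives
\begin{equation*}
  E-h_0V\le3E_e-\kappa V_e,\qquad\kappa=m_1+1.87(h_0-m_1)=2.198\ldots
\end{equation*}
We add these inequalities for $e=e_1,e_2,e_3$. Since $\kappa<3\mu_1$, the quotient
$(3\mu_\ell-\kappa)/(\mu_\ell-\mu_1)$ is positive and decreasing for $\ell\ge2$, and we obtain
\begin{equation*}
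  3(\mu_1-h_0)V+3E_+\le\sum_{\ell\ge2}(3\mu_\ell-\kappa)a_\ell
  \le\frac{3\mu_2-\kappa}{\mu_2-\mu_1}E_+\le5.33\,E_+.
\end{equation*}
But $3(\mu_1-h_0)>0.380$, while $2.33\,E_+<0.378\,V$ by \eqref{5.8}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}.i)]
For $k\le2$ the claim is contained in \cite{MS} and \cite{MP}. For $k\ge3$ it follows from
Propositions \ref{prop2.3} and \ref{prop5.2}.
\end{proof}

\section{Singular minimizers}\label{Examples}
Applying \eqref{2.1} on almost every slice $x''=const$, we see that a map which is minimizing in
all balls remains so when it is extended as a constant in additional variables $x''$. It
therefore suffices to construct point singularities.

\begin{proof}[Proof of Theorem \ref{thm1.3}.iii)]
Let $n=n_*(s)$ and $u=(x/|x|,0)$, so that $(-\Delta)^su=\mu_1|x|^{-2s}u$. For $\Phi$ as in
\eqref{2.1} we have $2u\cdot\phi=-|\phi|^2$. After multiplication by $c_s$, the left hand side of
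\eqref{2.1} thus equals
\begin{equation*}
  c_s\int_{\R^{n+1}_+}y^{1-2s}|\nabla\Phi|^2dX-\mu_1\int_{\R^n}\frac{|\phi|^2}{|x|^{2s}}\,dx
  \ge(h_0-\mu_1)\int_{\R^n}\frac{|\phi|^2}{|x|^{2s}}\,dx\ge0.
\end{equation*}
Here we used the sharp fractional Hardy inequality of Herbst \cite{Herbst}, whose constant is
$h_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
Let $\tilde U=U_*+\Phi$ be a competitor in \eqref{2.1}. Projecting onto the closed unit ball
$\bar B\subset\R^n$ does not increase the energy, so we may assume that $|\tilde U|\le1$. We construct a null
Lagrangian $L$ with $L(\tilde U)\le|\nabla\tilde U|^2$ and $L(U_*)=|\nabla U_*|^2$.

By \eqref{5.1} and the formula for $g$ in the Appendix, $g$ is a diffeomorphism from
$[0,\pi/2]$ to $[0,1]$ and extends smoothly as an odd function. We write points of $\bar B$ as
$z=g(\vartheta)\nu$ with $\nu\in S^{n-1}$, and we set
\begin{equation*}
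  \beta=\frac{g'^2}{n-1},\qquad
  p(\vartheta)=\Big(2\int_0^\vartheta\beta(t)\sin t\cos t\,dt\Big)^{1/2},\qquad
  q(\vartheta)=\int_\vartheta^{\pi/2}\beta(t)\sin t\,dt.
\end{equation*}
Then
\begin{equation}\label{6.1}
  (n-2)p^2+\beta\sin^2\vartheta=g^2.
\end{equation}
Indeed, both sides vanish at $0$, and their derivatives agree because \eqref{5.1} gives
$(g'\sin\vartheta)'=(n-1)g/\sin\vartheta-(n-2)g'\cos\vartheta$.

The functions $a=p(\vartheta)\nu$, $b=\sin\vartheta\,\nu$, and $q$ are of class $C^1$ on $\bar B$,
and $q=0$ on $\partial B$. We compose them with $\tilde U$ and define
\begin{equation*}
  L(\tilde U)=(\dv_xa)^2-\sum_{i,j=1}^n\partial_ia^j\partial_ja^i
  +2\big(\partial_yq\,\dv_xb-\nabla_xq\cdot\partial_yb\big).
\end{equation*}
This is a sum of Jacobian determinants. Those formed from $a$ involve only horizontal derivatives.
Each of the others contains the function $q$, which has zero trace on $\R^n$ both for $\tilde U$ and
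for $U_*$. Since $\Phi$ has compact support, integration by parts gives
\begin{equation}\label{6.2}
  \int_{\R^{n+1}_+}\big(L(\tilde U)-L(U_*)\big)dX=0.
\end{equation}

Almost everywhere on the set where $\tilde U=0$ we have $\nabla\tilde U=0$. At any other point write
$\tilde U=g(\vartheta)\nu$. Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of
$\nu^\perp\subset\R^n$, and let $e_0=(\nu\cos\vartheta,-\sin\vartheta)\in\R^{n+1}$. For
$0\le\alpha\le n-1$ and $1\le i\le n-1$ set
\begin{equation*}
  M_{0\alpha}=\partial_{e_\alpha}\vartheta,\qquad M_{i\alpha}=e_i\cdot\partial_{e_\alpha}\nu.
\end{equation*}
Let $\partial_\nu$ denote the derivative in the direction $(\nu,0)$. The terms of $L$ formed from $a$
equal
\begin{equation*}
  p^2\sum_{i\ne j}(M_{ii}M_{jj}-M_{ij}M_{ji})
  +2pp'\sum_i\big(\partial_\nu\vartheta\,M_{ii}-M_{0i}\,e_i\cdot\partial_\nu\nu\big),
\end{equation*}
and the remaining terms equal
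\begin{equation*}
  2q'\sin\vartheta\sum_i\big(\partial_y\vartheta\,M_{ii}-M_{0i}\,e_i\cdot\partial_y\nu\big).
\end{equation*}
Since $pp'=\beta\sin\vartheta\cos\vartheta$ and $q'=-\beta\sin\vartheta$, we find
\begin{equation*}
  L(\tilde U)=p^2\sum_{i\ne j}(M_{ii}M_{jj}-M_{ij}M_{ji})
  +2\beta\sin\vartheta\sum_i(M_{00}M_{ii}-M_{0i}M_{i0}).
\end{equation*}
By Young's inequality,
\begin{equation*}
 \begin{split}
  L(\tilde U)&\le(n-1)\beta M_{00}^2+\big((n-2)p^2+\beta\sin^2\vartheta\big)\sum_iM_{ii}^2\\
  &\qquad+p^2\sum_{i\ne j}M_{ij}^2+\beta\sum_iM_{0i}^2+\beta\sin^2\vartheta\sum_iM_{i0}^2.
 \end{split}
\end{equation*}
The sum over $i\ne j$ is empty for $n=2$, and $p^2\le g^2$ for $n\ge3$ by \eqref{6.1}.
Using \eqref{6.1} once more we conclude that
\begin{equation*}
  L(\tilde U)\le g'^2|\nabla\vartheta|^2+g^2|\nabla\nu|^2=|\nabla\tilde U|^2.
\end{equation*}
For $U_*$ the matrix $M$ is diagonal with $M_{00}=M_{ii}\sin\theta=1/|X|$, and the derivative in the
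remaining, radial direction vanishes. So equality holds at each step. Together with
\eqref{6.2} this proves \eqref{2.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}.ii)]
For $k\le4$ use Theorem \ref{thm1.2} in dimension $k+1$ and add variables. For $k\ge7$ use
Theorem \ref{thm1.3}.iii) with $n_*(1/2)=6$. The latter also gives the singular minimizers
in dimension $6$ for $k=5,6$.
\end{proof}

\section{Appendix}
Here we verify \eqref{5.7}. Multiplying \eqref{5.1} by $g^3$ and integrating, we obtain
$3\int g^2g'^2=\mu_1-(n-1)\int g^4/\sin^2\theta$. Hence
\begin{equation*}
  J=\frac23\mu_1-K,\qquad
  K=\int_0^{\pi/2}g^4\Big(c+\frac{2(n-1)}{3\sin^2\theta}\Big)\sin^{n-1}\theta\,d\theta,
\end{equation*}
and we only need upper bounds for $g$. The solution of \eqref{5.1} is
\begin{equation*}
  g(\theta)=\mu_1\sin^{1-n}\theta\int_0^\theta\sin^{n-1}t\,dt;
\end{equation*}
that is, $Tg:=g'+(n-1)g\cot\theta=\mu_1$. Suppose that $\tilde g$ is bounded with
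$\tilde g(\pi/2)=1$, and that $T\tilde g-\mu_1$ changes sign at most once, from positive to negative.
Then $(\tilde g-g)\sin^{n-1}\theta$ vanishes at both end points and first increases, then
decreases. Thus $g\le\tilde g$. In the following let $\tau=\tan(\theta/2)$.

For $n=3$ we take $\tilde g=\tau$, with $T\tilde g=(3-\tau^2)/2$. Then
\begin{equation*}
  I\le\frac{3\pi}4-2<0.357,\qquad
  K\le\frac73\int_0^{\pi/2}\tau^4d\theta=\frac73\Big(\frac\pi2-\frac43\Big)<0.555,
\end{equation*}
and $J>0.29$.

For $n=4$ we have exactly $g=(3\tau+\tau^3)/4$. The substitution $v=\tau^2$ gives
\begin{equation*}
  I=\log2-\frac5{12},\qquad 2\int g^2g'^2=\frac{423}{640},\qquad
  \int g^4=\frac{65}{128}-\frac12\log2.
\end{equation*}
Thus $I<0.277$, and $J=\frac98\log2-\frac{1233}{2560}>0.298$.

For $n=5$ we take $\tilde g=\tau(17+8\tau^2)/25\le\tau$. Then $T\tilde g=1.7+0.1\,\tau^2-0.16\,\tau^4$
is a concave function of $\tau^2$ which exceeds $\mu_1$ at $\tau=0$. So $g\le\tilde g$, and
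\begin{equation*}
  I\le\int_0^{\pi/2}\tau^2\sin^4\theta\,d\theta=\frac{5\pi}{16}-\frac23<0.316.
\end{equation*}
Finally, by partial fractions,
\begin{equation*}
 \begin{split}
  K&\le\frac{64}{3\cdot25^4}\int_0^1\frac{\tau^6(17+8\tau^2)^4(1+8\tau^2+\tau^4)}{(1+\tau^2)^5}\,d\tau\\
  &=\frac{64}{3\cdot25^4}\Big(\frac{11102865}{256}\,\pi-\frac{29740913}{252}\Big)=0.9957\ldots<1,
 \end{split}
\end{equation*}
and $J>32/(9\pi)-1>0.131$.

\end{document}
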